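# Optimal design with perimeter penalization: full regularity in the plane, and minimizing Taylor-type cones in dimension nine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimizers of a two-phase Dirichlet energy plus the perimeter of the interface. In the plane we prove that the interface has no singular points, for every ratio of the conductivities, with or without a volume constraint. This settles a conjecture of Larsen. The result holds for anisotropic energies whose coefficients are merely continuous in $(x,u)$, and it rests on a Liouville theorem for entire minimizers. We also show that this Liouville theorem fails in every dimension $n\ge 9$: there is a minimizing cone with nonzero mean curvature whose potential is homogeneous of degree $1/2$. Hence Lin's $C^{0,1/2}$ estimate is optimal.

## 1. Introduction

Let $0<\alpha<\beta$. Ambrosio and Buttazzo [AB] and Lin [Lin] introduced the problem of minimizing

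$$\int_\Omega\sigma_A|\nabla u|^2\,dx+P(A;\Omega),\qquad \sigma_A=\alpha 1_A+\beta 1_{\Omega\setminus A},\tag{1.1}$$

over sets $A\subset\Omega\subset\mathbb R^n$ and functions $u$ with given boundary values, possibly with $|A|$ prescribed. The two terms scale in the same way when $u$ is homogeneous of degree $1/2$. The basic question is whether the bulk term can create singularities of the interface.

### Previous results

* Lin [Lin] proved that $u\in C^{0,1/2}_{\rm loc}$ and that the interface is regular outside an $\mathcal H^{n-1}$-null set. Lin and Kohn [LK] treated more general energies.
* De Philippis and Figalli [DF] and Fusco and Julin [FJ] showed that the singular set has dimension at most $n-1-\varepsilon$. Esposito and Lamberti [EL] extended this to quadratic energies with Hölder coefficients, with exponent larger than $(n-1)/n$ in $x$.
* In the plane, Larsen [La1, La2] proved that the components of $A$ have $C^1$ boundaries and lie at positive distance from one another. This leaves open the accumulation of infinitely many components. He conjectured that the whole interface is regular.
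* The conjecture was known only for small contrast. Esposito and Fusco [EF] obtained the threshold $\beta/\alpha=5/3$. The best result, due to Lamberti and Lemenant [LL], covers $\beta/\alpha<4$.
* Cones carrying a $\frac12$-homogeneous potential, known as Taylor cones, were studied as critical points in [FJ]. To our knowledge, no such cone was known to be minimizing.

### New results

A *pair* $(A,u)$ in an open set $\Omega$ consists of a set of locally finite perimeter and a function $u\in H^1_{\rm loc}(\Omega)$. Its *interface* $\Gamma$ is the closure in $\Omega$ of the reduced boundary $\partial^*A$. A *competitor in* $U\Subset\Omega$ is a pair that agrees with $(A,u)$ outside a compact subset of $U$. Consider

$$\mathcal F(A,u;U)=\int_{U\cap A}W_0(x,u,\nabla u)+\int_{U\setminus A}W_1(x,u,\nabla u)+P(A;U).$$

We assume that the $W_i$ are Borel functions, and that there are a constant $L$ and continuous symmetric matrices $M_i(x,s)$ with

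$$|W_i(x,s,\xi)-M_i(x,s)\xi\cdot\xi|\le L(1+|\xi|),\qquad L^{-1}I\le M_0,\qquad M_0+L^{-1}I\le M_1\le LI.\tag{1.2}$$

This class contains (1.1) and all the functionals of [EL]. In the notation of [EL], $A=\Omega\setminus E$, $W_0=F$ and $W_1=F+G$.

A pair is a *$(\Lambda,\theta)$-minimizer* if

$$\mathcal F(A,u;B)\le\mathcal F(A',u';B)+\Lambda|A\triangle A'|^\theta$$

for every ball $B\Subset\Omega$ and every competitor in $B$. It is a *volume-constrained minimizer* if $\mathcal F(A,u;U)\le \mathcal F(A',u';U)$ for every open $U\Subset\Omega$ and every competitor in $U$ with $|A'\cap U|=|A\cap U|$.

**Theorem 1 (full regularity in the plane).** *Let $\Omega\subset\mathbb R^2$ and assume (1.2). Let $(A,u)$ be a $(\Lambda,\theta)$-minimizer with $\frac12<\theta\le1$, or a volume-constrained minimizer, in which case put $\theta=1$. Then:*

1. *$\Gamma$ is an embedded one-dimensional submanifold of $\Omega$, without boundary, of class $C^{1,\mu}$ for every $\mu<\theta-\frac12$;*
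2. *each compact subset of $\Omega$ meets only finitely many components of $\Omega\setminus\Gamma$;*
3. *$u\in C^{0,s}_{\rm loc}(\Omega)$ for every $s<1$.*

For (1.1), the known bootstrap (see the remarks after [FJ, Theorem 1.2]) then gives $\Gamma\in C^\infty$. So Larsen's conjecture holds for all $0<\alpha<\beta$.

For constant symmetric matrices $0<M_0<M_1$, put

$$\mathcal J(A,u;U)=\int_U\sigma_A\nabla u\cdot\nabla u+P(A;U),\qquad\sigma_A=M_01_A+M_11_{\mathbb R^n\setminus A}.$$

An *entire minimizer* is a pair in $\mathbb R^n$ that minimizes $\mathcal J$ in every ball.

**Theorem 2 (Liouville theorem).** *Let $(A,u)$ be an entire minimizer in $\mathbb R^2$ with $\int_{B_r(x)}|\nabla u|^2\le Cr$ for all $x$ and $r$. Then $u$ is constant, and $A$ is empty, a half-plane or the plane, up to a null set.*

**Theorem 3 (minimizing Taylor-type cones).** *Let $n\ge9$. There are a number $\beta>\alpha=1$, a cone $A\subset\mathbb R^n$ and a nonzero $\frac12$-homogeneous function $u$ such that $(A,u)$ is an entire minimizer of the isotropic energy (1.1). The mean curvature of $\partial A$ does not vanish identically, and $u\notin C^{0,s}_{\rm loc}$ for any $s>\frac12$.*

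Thus the bulk term creates no singularities in the plane, while in high dimensions it creates singularities that are not modelled on minimal cones. We do not improve the bound $n-1-\varepsilon$ when $n\ge3$. The validity of the Liouville property for $u$ when $3\le n\le 8$ remains open.

### Method and credits

The key step for Theorem 2 is Proposition 8, which says that the phase $A$ of an entire minimizer has no isolated bounded piece. The strategy of translating such a piece, and the topological reduction to it, come from Deangelis's solution of the Mumford–Shah conjecture [De]. In place of his second-variation argument we use the polarization principle of Hashin and Shtrikman [HS]. It gives an upper bound for the energy that is exactly harmonic in the translation vector, as in Earnshaw's theorem. A dilation then gives the contradiction. Section 2 and Lemma 7 adapt arguments of [Lin, FJ, EL]. We include their proofs because our coefficients are only continuous.

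The cone in Theorem 3 is a perturbation of the Lawson cone over $S^1\times S^6$. Its minimality follows from a quantitative calibration, in the sense of De Philippis and Maggi [DM] and Liu [Liu], combined with a dual estimate for the bulk energy.

## 2. Compactness and decay

In Sections 2–4 we have $n=2$. Write $D(x,r)=\int_{B_r(x)}|\nabla u|^2$. A set is *flat* if it is empty, a half-plane or the plane. We say that $A$ is *$\varepsilon$-flat in $B_r(x)$* if $|(A\triangle \Pi)\cap B_r(x)|\le\varepsilon r^2$ for some flat set $\Pi$. We say that $u$ is *in equilibrium* if it minimizes $\mathcal F(A,\cdot)$ under compactly supported variations. This holds for both kinds of minimizer in Theorem 1.

We use three standard facts.

**(F1)** [Gi, Chapter 6]. If $u$ is in equilibrium, there are $p>2$ and $C$, depending only on $L$, such that for $B_r(x)\Subset\Omega$

$$\Big(r^{-2}\int_{B_{r/2}(x)}|\nabla u|^p\Big)^{2/p}\le C\big(1+r^{-2}D(x,r)\big).$$

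In particular $u$ is continuous. For $\mathcal J$ the summand $1$ can be omitted.

**(F2)** [CKV]. If $\Pi$ is flat and $\operatorname{div}(\sigma_\Pi\nabla v)=0$ in $B_1$, then $v$ is smooth up to $\partial\Pi$ from each side, and $\sup_{B_{1/2}}|\nabla v|^2\le C(L)\int_{B_1}|\nabla v|^2$.

**(F3)** [Ta], [Ma, Chapter 28]. Let $0<\mu<\frac12$. Suppose that, locally uniformly and for small $r$,
$$P(A;B_r(x))\le P(A';B_r(x))+Cr^{1+2\mu}\quad\text{whenever } A\triangle A'\Subset B_r(x).$$
Then $\Gamma$ is an embedded $C^{1,\mu}$ curve. A set that minimizes perimeter in every disc of $\mathbb R^2$ is flat.

Given points $x_k$ and numbers $r_k,t_k>0$, set

$$A_k=\frac{A-x_k}{r_k},\qquad v_k(y)=\frac{u(x_k+r_ky)-u(x_k)}{t_k}.$$

We consider two situations.

* *Local case:* $u$ is in equilibrium, $x_k\to x_\infty\in\Omega$, $r_k\to0$, $t_k\to0$ and $t_k/r_k\to\infty$. Here $\mathcal J$ and $\sigma$ are formed with the matrices $M_i(x_\infty,u(x_\infty))$.
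* *Entire case:* $(A,u)$ is an entire minimizer, and $x_k,r_k,t_k$ are arbitrary.

**Lemma 4.** *In either case, suppose that $A_k\to A_\infty$ in $L^1_{\rm loc}(B_R)$ and that $\nabla v_k$ is bounded in $L^2_{\rm loc}(B_R)$, where $0<R\le\infty$.*

*(i) A subsequence of $v_k$ converges strongly in $H^1_{\rm loc}(B_R)$ to a solution $v$ of $\operatorname{div}(\sigma_{A_\infty}\nabla v)=0$.*

*(ii) Suppose also that $R=\infty$ and $t_k=\sqrt{r_k}$, and, in the local case, that $(A,u)$ is a $(\Lambda,\theta)$-minimizer with $\theta>\frac12$. Then $(A_\infty,v)$ is an entire minimizer.*

*Proof.* By (F1), $v_k$ is bounded in $W^{1,p}_{\rm loc}$. A subsequence therefore converges weakly and locally uniformly to some $v$, and $|\nabla v_k|^2$ is locally equi-integrable.

Let $U\Subset B_R$. Suppose that $A_k'\to A'$ in $L^1(U)$, that $w_k$ is bounded in $H^1(U)$, and that $|\nabla w_k|^2$ is equi-integrable. Scale $(A_k',w_k)$ back to the original variables. Its bulk energy in $x_k+r_kU$, divided by $t_k^2$, is

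$$\int_U\sigma_{A'}\nabla w_k\cdot\nabla w_k+o(1).\tag{2.1}$$

Indeed, the quadratic coefficients are bounded and converge in measure. In the local case the remaining terms are $O(r_k/t_k)$.

(i) Compare $v_k$ with $v_k+\eta(v-v_k)$, where $0\le\eta\le1$ is a cutoff. By (2.1), convexity and the uniform convergence,

$$\limsup_k\int\eta\,\sigma_{A_\infty}\nabla v_k\cdot\nabla v_k\le\int\eta\,\sigma_{A_\infty}\nabla v\cdot\nabla v .$$

This gives strong convergence. Comparison with $v_k+\varphi$, for $\varphi\in C_c^\infty$, gives the equation.

(ii) Let $(A',v')$ be a competitor for $(A_\infty,v)$ in $B_\rho$. After increasing $\rho$ and passing to a subsequence, we may assume that none of the perimeter measures charges $\partial B_\rho$, and that the traces of $1_{A_k}$ converge to that of $1_{A_\infty}$ in $L^1(\partial B_\rho)$. Use the competitors

$$\big((A'\cap B_\rho)\cup(A_k\setminus B_\rho),\ v_k+v'-v\big).$$

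The perimeter created on $\partial B_\rho$ tends to zero. In the local case the rescaled penalty is $O(r_k^{2\theta-1})$. Now (2.1), part (i) and lower semicontinuity of the perimeter give $\mathcal J(A_\infty,v;B_\rho)\le\mathcal J(A',v';B_\rho)$. ∎

By (1.2), $W_1-W_0\ge(2L)^{-1}|\xi|^2-C$. Comparing a $(\Lambda,\theta)$-minimizer with $(A\cup B_r(x),u)$ therefore gives

$$P(A;B_r(x))+\int_{B_r(x)\setminus A}|\nabla u|^2\le Cr\qquad(B_r(x)\Subset\Omega,\ r\le1).\tag{2.2}$$

For an entire minimizer the same comparison gives

$$P(A;B_r(x))\le2\pi r\qquad\text{for all }x,r.\tag{2.3}$$

**Lemma 5.** *There is $C_0=C_0(L)$ with the following property. Let $u$ be in equilibrium, let $\mathcal K\subset\Omega$ be compact, and let $0<\tau<\frac12$. Then there is $\varepsilon>0$ such that*

$$D(x,\tau r)\le C_0\tau^2D(x,r)\tag{2.4}$$

*whenever $x\in \mathcal K$, $r\le\varepsilon$, and one of the following holds:*

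*(a) $A$ is $\varepsilon$-flat in $B_r(x)$ and $D(x,r)\ge r^2/\varepsilon$;*

*(b) $(A,u)$ is a $(\Lambda,\theta)$-minimizer with $\theta>\frac12$, and $D(x,r)\ge r/\varepsilon$.*

*For an entire minimizer, there is $\varepsilon=\varepsilon(\tau)>0$ such that (2.4) holds in every disc in which $A$ is $\varepsilon$-flat.*

*Proof.* Suppose that (2.4) fails in discs $B_{r_k}(x_k)$ satisfying the hypotheses with $\varepsilon_k\to0$. Apply Lemma 4(i) in $B_1$ with $t_k^2=D(x_k,r_k)$.

In case (a) and in the entire case, a subsequence of $A_k$ converges to a flat set. In case (b), (2.2) gives compactness of $A_k$ and shows that $\nabla v=0$ outside $A_\infty$. Hence $\operatorname{div}(M_0\nabla v)=0$.

In all cases (F2) applies to $v$, so

$$\frac{D(x_k,\tau r_k)}{D(x_k,r_k)}\to\int_{B_\tau}|\nabla v|^2\le \pi C(L)\tau^2.$$

This is a contradiction if $C_0>\pi C(L)$. ∎

**Corollary 6.** *Let $\mathcal K\subset\Omega$ be compact. The following bounds hold for all $x\in\mathcal K$ and all small $r$.*

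*(i) For a $(\Lambda,\theta)$-minimizer with $\theta>\frac12$, we have $D(x,r)\le Cr$.*

*(ii) Let $u$ be in equilibrium. Suppose that for each $\varepsilon>0$ there is $r_\varepsilon>0$ such that $A$ is $\varepsilon$-flat in $B_r(x)$ for all $x\in \mathcal K$ and $r\le r_\varepsilon$. Then $D(x,r)\le C_\delta r^{2-\delta}$ for every $\delta>0$.*

*Proof.* For each $\tau$ and all small $r$, Lemma 5 gives $D(x,\tau r)\le C_0\tau^2D(x,r)+C_\tau r^\gamma$. Here $\gamma=1$ in (i) and $\gamma=2-\delta$ in (ii). Choose $\tau$ with $C_0\tau^2\le\frac12\tau^\gamma$ and iterate. ∎

## 3. The Liouville theorem

In this section $(A,u)$ is as in Theorem 2, and $Q=M_1-M_0>0$.

**Lemma 7.** $\mathcal H^1(\Gamma\setminus\partial^*A)=0$.

*Proof.* Fix $x\in\partial^*A$ and let $e(r)=r^{-1}\big(D(x,r)+P(A;B_r(x))\big)$. Then $e\le C_1$, with $C_1$ independent of $x$.

Let $\tau<\frac14$, and suppose that $P(A;B_r(x))\le\varepsilon_1(\tau)r$ with $\varepsilon_1(\tau)$ small. The relative isoperimetric inequality and Lemma 5 give $D(x,2\tau r)\le4C_0\tau^2D(x,r)$. By slicing, there is $\rho\in(\tau r,2\tau r)$ such that both traces of $1_A$ on $\partial B_\rho(x)$ equal the same constant. Replacing $1_A$ by that constant in $B_\rho(x)$ gives $P(A;B_\rho(x))\le CD(x,\rho)$. Hence

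$$e(\tau r)\le C_2\tau e(r),$$

with $C_2$ independent of $\tau$.

Choose $\tau_0$ with $C_2\tau_0\le\frac12$, and then $\tau_1$ with $C_1C_2\tau_1\le\varepsilon_1(\tau_0)$. If $P(A;B_r(x))\le\varepsilon_1(\tau_1)r$ for some $r$, induction gives $e(\tau_0^k\tau_1r)\le2^{-k}\varepsilon_1(\tau_0)$. This is impossible at a point of $\partial^*A$.

Thus $P(A;B_r(x))\ge cr$ for all $r$ and all $x\in\partial^*A$, and by approximation for all $x\in\Gamma$. The density theorem [AFP, Theorem 2.56] gives the claim. ∎

The function $1_A$ is a.e. constant on each component of $\mathbb R^2\setminus\Gamma$, and $|\Gamma|=0$. From now on we represent $A$ by the union of $\Gamma$ and the components on which $1_A=1$. Then $A$ is the closure of its interior, and $\partial A=\Gamma$.

### No isolated pieces

**Proposition 8.** *No nonempty compact subset of $A$ is relatively open in $A$.*

*Proof.* Suppose that $A\cap O$ is nonempty and compact for some open set $O$. Let $U$ be a component of $O$ that meets $A$. Then $K=A\cap U$ is compact and has nonempty interior. In particular $0<P(K)<\infty$.

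*Step 1: reduction to a problem in a fixed external field.* Let $\mathcal V$ be the closure in $L^2(\mathbb R^2;\mathbb R^2)$ of the gradients of test functions. For $q\in L^2(\mathbb R^2;\mathbb R^2)$, define $\nabla w_q\in\mathcal V$ by

$$\int M_1\nabla w_q\cdot\nabla\psi=\int q\cdot\nabla\psi\qquad\text{for all }\nabla\psi\in\mathcal V.$$

Write $\|w\|^2=\int M_1\nabla w\cdot\nabla w$, and let $\langle\cdot,\cdot\rangle$ be the associated inner product. Put

$$p_A=1_AQ\nabla u,\qquad p=1_KQ\nabla u,\qquad h=u-w_p.$$

The equation for $u$ reads $\operatorname{div}(M_1\nabla u-p_A)=0$, and $p_A=p$ in $U$. Hence $\operatorname{div}(M_1\nabla h)=0$ in all of $U$, including across $K$. So $h$ is analytic in $U$.

For a compact set $K'\subset U$ of finite perimeter and a field $q\in L^2$ vanishing outside $K'$, define

$$\mathcal G(K',q)=P(K')+\int Q^{-1}q\cdot q-\|w_q\|^2-2\int q\cdot\nabla h .$$

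We claim that

$$\mathcal G(K,p)\le\mathcal G(K',q).\tag{3.1}$$

Let $A'=(A\setminus K)\cup K'$ and $p'=p_A-p+q$. Since $p'$ vanishes outside $A'$, completing the square gives

$$\sigma_{A'}\xi\cdot\xi\le M_1\xi\cdot\xi-2p'\cdot\xi+Q^{-1}p'\cdot p'\qquad\text{for all }\xi.$$

Equality holds when $(A',p',\xi)=(A,p_A,\nabla u)$. Compare $(A,u)$ with $(A',u+\psi)$, where $\psi\in C_c^\infty(\mathbb R^2)$, and use the equation for $u$. This gives

$$0\le P(K')-P(K)+\int\big(Q^{-1}q\cdot q-Q^{-1}p\cdot p\big)+\|\psi\|^2-2\int(q-p)\cdot(\nabla u+\nabla\psi).$$

The right side is continuous in $\nabla\psi\in L^2$, so we may take $\psi=w_q-w_p$. Since $u=h+w_p$, the last two terms become

$$-\|w_q-w_p\|^2-2\langle w_q-w_p,w_p\rangle-2\int(q-p)\cdot\nabla h=\|w_p\|^2-\|w_q\|^2-2\int(q-p)\cdot\nabla h .$$

This proves (3.1).

*Step 2: translations.* The first three terms of $\mathcal G$ are translation invariant. For $z$ in a small disc about $0$ we therefore have

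$$\mathcal G\big(K+z,\,p(\cdot-z)\big)=\text{const}-2\int_Kp(x)\cdot\nabla h(x+z)\,dx .$$

This function of $z$ is annihilated by $\operatorname{div}_z(M_1\nabla_z)$. By (3.1) it has a minimum at $z=0$. By the strong maximum principle it is constant.

So for every small $z$, the field $p(\cdot-z)$ minimizes $\mathcal G(K+z,\cdot)$. Its Euler–Lagrange equation, translated back to $K$, is

$$Q^{-1}p(x)-\nabla w_p(x)=\nabla h(x+z)\qquad\text{for a.e. }x\in K.$$

The left side does not depend on $z$. Since $K$ has interior points, $\nabla h$ is constant on some disc. By analyticity, $\nabla h$ is constant on the connected set $U$.

*Step 3: dilations.* For $\lambda$ near $1$ we have $\lambda K\subset U$. Since $\nabla h$ is constant, scaling gives

$$\mathcal G\big(\lambda K,\,p(\cdot/\lambda)\big)=\lambda P(K)+\lambda^2c$$

for some real number $c$. By (3.1) this has a local minimum at $\lambda=1$. Hence $P(K)+2c=0$ and $c\ge0$, which contradicts $P(K)>0$. ∎

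### Convexity

**Lemma 9.** *$A$ is a union of finitely many convex sets.*

*Proof.* *Step 1: if $\Pi$ is an open half-plane, then $\Pi\setminus A$ has no bounded component.*

Suppose that $V$ is such a component. Then $\partial V\subset\Gamma\cup\partial\Pi$. By Lemma 7, $V$ has finite perimeter, and $\partial^*V\cap\Pi\subset\partial^*A$ up to an $\mathcal H^1$-null set. Since $V$ and $A$ are disjoint, in a large disc $B$ we have

$$P(A\cup V;B)-P(A;B)=P(V)-2\mathcal H^1(\partial^*V\cap\partial^*A)\le\mathcal H^1(\partial^*V\cap\partial\Pi)-\mathcal H^1(\partial^*V\cap\Pi).$$

Let $e$ be the inner normal of $\Pi$. By the divergence theorem, the right side equals $-\int_{\partial^*V\cap\Pi}(1-e\cdot\nu_V)$. This is strictly negative, because the normal of a bounded set of positive measure cannot be parallel to $e$ almost everywhere. Enlarging $A$ does not increase the bulk energy, so minimality is contradicted.

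*Step 2: if $x$ and $y$ lie in a compact connected set $C\subset A$, then $[x,y]\subset A$.*

Suppose that $z\in[x,y]\setminus A$. Let $\ell$ be the line through $x$ and $y$, and let $\Pi^\pm$ be the open half-planes it bounds. A small disc about $z$ misses $A$. Its two halves lie in components of $\Pi^\pm\setminus A$, and these are unbounded by Step 1.

Choose $R$ with $C\subset B_R(z)$. Join $z$ to $\partial B_R(z)$ by a simple polygonal arc in each of the two components. The two arcs form a crosscut of $B_R(z)$ that avoids $A$, meets $\ell$ only at $z$, and has its endpoints on opposite sides of $\ell$. It therefore separates $x$ from $y$ in $B_R(z)$. This contradicts the connectedness of $C$.

*Step 3: counting.* Call two points of $A$ equivalent if they lie in a common compact connected subset of $A$. By Step 2, each equivalence class is convex. Suppose that $B_R$ contains $m\ge2$ pairwise inequivalent points. They lie in distinct components $C_1,\dots,C_m$ of the compact set $A\cap\overline B_{2R}$.

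Each $C_i$ meets $\partial B_{2R}$. To see this, recall that a component of a compact metric space is the intersection of the clopen sets containing it. If $C_i$ missed $\partial B_{2R}$, then by compactness some clopen subset of $A\cap\overline B_{2R}$ would contain $C_i$ and miss $\partial B_{2R}$. That subset would be compact and relatively open in $A$, contrary to Proposition 8.

So for $R<\rho<2R$, each $C_i\cap\partial B_\rho$ is a nonempty, closed, proper subset of the circle. Its boundary points relative to the circle cannot be interior to $A$, so they belong to $\Gamma$. The coarea inequality, Lemma 7 and (2.3) give

$$mR\le\int_R^{2R}\#(\Gamma\cap\partial B_\rho)\,d\rho\le\mathcal H^1(\Gamma\cap B_{2R})\le4\pi R .$$

Hence there are at most twelve classes. ∎

### Proof of Theorem 2

If $C$ is closed and convex and $x_0\in C$, then $(C-x_0)/R$ decreases to the recession cone of $C$ as $R\to\infty$. By Lemma 9, $A/R$ therefore converges in $L^1_{\rm loc}$ to a finite union $A_\infty$ of convex cones. By Lemma 4(ii), $(A_\infty,v)$ is an entire minimizer for some $v$.

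We claim that $A_\infty$ is flat. We may assume that both $A_\infty$ and its complement have positive measure. The interface then consists of finitely many rays, and the phases alternate between the sectors they bound.

Near a point of one ray other than the origin, choose Euclidean coordinates in which $A_\infty=\{x_2\le0\}$. Add to $A_\infty$ the region $\{0<x_2<t\varphi(x_1)\}$, where $\varphi\ge0$ is a test function with small support. Minimality gives

$$\int_{\{0<x_2<t\varphi(x_1)\}}Q\nabla v\cdot\nabla v\le\int\Big(\sqrt{1+t^2\varphi'^2}-1\Big)dx_1=O(t^2).$$

By (F2), $v$ is smooth up to the ray. Dividing by $t$ and letting $t\downarrow0$ shows that the trace of $\nabla v$ from outside $A_\infty$ vanishes. The tangential derivative and the conormal flux are continuous across the ray, so the trace from inside vanishes too.

By uniqueness for the Cauchy problem, $v$ is constant in every sector. Hence $A_\infty$ minimizes perimeter, and it is flat by (F3). This proves the claim.

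Fix $\tau<\frac12$ with $C_0\tau\le\frac12$. By the claim and Lemma 5, for all large $R$,

$$\frac{D(0,R)}{R}\le\frac12\,\frac{D(0,R/\tau)}{R/\tau}.$$

Since $D(0,R)/R$ is bounded, iteration gives $D(0,R)=0$. So $u$ is constant. Then $A$ minimizes perimeter, and it is flat by (F3). ∎

## 4. Proof of Theorem 1

**$(\Lambda,\theta)$-minimizers.** Let $\mathcal K\subset\Omega$ be compact. Take any $x_k\in\mathcal K$ and $r_k\to0$, and let $t_k=\sqrt{r_k}$. By (2.2), Corollary 6(i) and Lemma 4(ii), a subsequence of $(A_k,v_k)$ converges to an entire minimizer that satisfies the growth bound of Theorem 2. The limit set is therefore flat.

Since the sequences were arbitrary, the hypothesis of Corollary 6(ii) holds. Thus, locally uniformly in $\Omega$,

$$D(x,r)\le C_\delta r^{2-\delta}\qquad\text{for every }\delta>0.\tag{4.1}$$

Morrey's lemma gives assertion 3. If $A\triangle A'\Subset B_r(x)$, comparison with $(A',u)$ gives

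$$P(A;B_r(x))\le P(A';B_r(x))+C\big(r^{2-\delta}+r^{2\theta}\big).$$

Assertion 1 follows from (F3). Assertion 2 follows because each point of $\Omega$ now has a neighbourhood that meets at most two components of $\Omega\setminus\Gamma$.

**Volume-constrained minimizers.** If $\Gamma=\emptyset$, Corollary 6(ii) gives the result. Otherwise, fix $x_0\in\Omega$ and choose $z\in\partial^*A\cap\Omega$ with $z\ne x_0$. Let $\nu$ be the outer normal at $z$. The blow-ups of $A$ at $z$ converge to a half-plane. So Corollary 6(ii), with $\mathcal K=\{z\}$, gives $D(z,\rho)\le C\rho^{9/5}$.

Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta\ge0$ and $\zeta(0)>0$. For small $\rho$ and $|t|$, let

$$\Phi(x)=x+t\rho\,\zeta\Big(\frac{x-z}\rho\Big)\nu .$$

Replace $A$ by $\Phi(A)$ and leave $u$ unchanged. The Jacobian of $\Phi$ is affine in $t$. The area therefore changes by exactly $c_\rho t\rho^2$, where $c_\rho\to\int_{\nu^\perp}\zeta\,d\mathcal H^1>0$ as $\rho\to0$. The perimeter increases by at most $C|t|\rho$. The bulk energy increases by at most $C(D(z,\rho)+\rho^2)\le C\rho^{9/5}$.

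Take a competitor in a small disc about $x_0$, and suppose that it changes the area by $m\neq0$. Restore the area near $z$, using $\rho=|m|^{1/3}$ and $|t|\le C|m|^{1/3}$. The cost is at most $C|m|^{3/5}$. So $(A,u)$ is a $(\Lambda,\frac35)$-minimizer near $x_0$. By the first part, $\Gamma$ is a $C^1$ curve and (4.1) holds throughout $\Omega$.

Now repeat the correction with $\rho$ fixed and $|t|\le C|m|$. Since $\Gamma$ is $C^1$, the set $A\triangle\Phi(A)$ is covered by $C/|m|$ discs of radius $C|m|$. By (4.1) the cost is at most $C_\delta|m|^{1-\delta}$. So $(A,u)$ is locally a $(\Lambda_\delta,1-\delta)$-minimizer for every small $\delta>0$. The first part then gives every exponent $\mu<\frac12$. ∎

## 5. Proof of Theorem 3

It suffices to treat $n=9$. The product of an entire minimizer with $\mathbb R^{n-9}$ is again an entire minimizer, by slicing.

Write $z=(x,y)\in\mathbb R^2\times\mathbb R^7$ and $r=|z|$. Let $\varphi$ be the polar angle of $x$, and let $\vartheta=\arctan(|x|/|y|)\in[0,\pi/2]$. The Lawson cone bounds

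$$A_0=\{6|x|^2<|y|^2\}=\{\vartheta<\vartheta_0\},\qquad\sin^2\vartheta_0=\tfrac17 .$$

In this section $\sigma_A=1$ on $A$ and $\sigma_A=\beta$ outside $A$. Normals point out of $A$.

### 5.1. A critical cone

Let $X^k$ be the space of even, $\pi$-periodic functions of $\varphi$ of class $C^{k,1/2}$. For small $\omega\in X^4$, put $A_\omega=\{\vartheta<\vartheta_0+\omega(\varphi)\}$.

Fix $t_0=\vartheta_0/2$ and $\zeta\in C_c^\infty(-t_0,t_0)$ with $\zeta(0)=1$. Let $\Psi_\omega$ be the map that preserves $r$, $\varphi$ and $y/|y|$, and sends $\vartheta$ to $\vartheta+\zeta(\vartheta-\vartheta_0)\omega(\varphi)$. It is a $1$-homogeneous diffeomorphism of $\mathbb R^9\setminus\{0\}$, and $\Psi_\omega(A_0)=A_\omega$.

**The potential.** Let $\lambda(\omega,\beta)$ be the first Dirichlet eigenvalue of

$$-\operatorname{div}_{S^8}(\sigma_{A_\omega}\nabla f)=\lambda\,\sigma_{A_\omega}f\qquad\text{on }S^8\cap\{x_1>0\}.$$

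It is simple. Let $f$ be the positive normalized eigenfunction, extended oddly in $x_1$ to an eigenfunction on $S^8$. By simplicity, $f$ is even in $x_2$ and invariant under rotations of $y$. Put $U=r^{1/2}f$. Then $U\in H^1_{\rm loc}(\mathbb R^9)$, and $\operatorname{div}(\sigma_{A_\omega}\nabla U)=0$ in $\mathbb R^9$ exactly when

$$\lambda=\tfrac12\big(\tfrac12+7\big)=\tfrac{15}4 .$$

We have $\lambda(0,1)=8>\frac{15}4$. For large $\beta$, use the test function $\eta(\vartheta)\cos\varphi$, where $\eta=0$ near $0$ and $\eta=1$ for $\vartheta\ge\vartheta_0$. On $S^8$, the variable $s=|x|^2$ has density proportional to $(1-s)^{5/2}$, and $|\nabla\cos\varphi|^2=s^{-1}\sin^2\varphi$. With $c=\sqrt{6/7}$ we obtain

$$\limsup_{\beta\to\infty}\lambda(0,\beta)\le\frac{\int_{1/7}^1s^{-1}(1-s)^{5/2}ds}{\int_{1/7}^1(1-s)^{5/2}ds}=\frac{\log\frac{1+c}{1-c}-2c-\frac23c^3-\frac25c^5}{\frac27c^7}<\frac{0.605}{0.166}<\frac{15}4 .$$

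Fix $\beta_1>1$ with $\lambda(0,\beta_1)<\frac{15}4$.

**The interface equation.** On $\partial A_\omega\setminus\{0\}$ define

$$g=(\beta-1)|\nabla_{\rm tan} U|^2+(1-\beta^{-1})(\sigma_{A_\omega}\partial_\nu U)^2 .\tag{5.1}$$

Both terms have the same value from the two sides. The function $g$ is $(-1)$-homogeneous. On $r=1$ it is an even, $\pi$-periodic function of $\varphi$, which we denote by $g(\omega,\beta)$.

Pull the eigenvalue problem back by $\Psi_\omega$. It becomes a transmission problem on $S^8$ across a fixed smooth hypersurface. Its coefficients are $C^{3,1/2}$ on each side and depend smoothly on $(\omega,\beta)$. The eigenvalue is simple among functions that are odd in $x_1$. By Schauder theory for transmission problems and the implicit function theorem, $\lambda$ and the pulled-back eigenfunction depend smoothly on $(\omega,\beta)$, the latter in the piecewise $C^{4,1/2}$ norm. In particular $g(\omega,\beta)$ is a smooth map into $X^2$.

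Let $H(\omega)\in X^2$ be the mean curvature (the sum of the principal curvatures) of $\partial A_\omega$ on $r=1$. The map $H$ is smooth, and $H(0)=\cot\vartheta_0-6\tan\vartheta_0=0$. Its derivative at $0$ is the Jacobi operator of the link $\partial A_0\cap S^8$. The link has $|\mathrm{II}|^2=7$, and $S^8$ has Ricci curvature $7$. Hence

$$DH(0)\omega=-7(\omega''+2\omega).$$

Since $2$ is not the square of an integer, this is an isomorphism $X^4\to X^2$. So $H$ has a smooth local inverse.

For small $\varepsilon>0$, the map $\omega\mapsto H^{-1}(\varepsilon g(\omega,\beta))$ is a contraction of a small closed ball of $X^4$, uniformly in $\beta\in[1,\beta_1]$. Its fixed point $\omega(\varepsilon,\beta)$ is continuous in $\beta$ and has norm at most $C\varepsilon$. By the intermediate value theorem, for each small $\varepsilon$ there is $\beta\in(1,\beta_1)$ with $\lambda(\omega(\varepsilon,\beta),\beta)=\frac{15}4$.

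With these choices put $A=A_\omega$, $\Gamma=\partial A$, $\Psi=\Psi_\omega$ and $u=\sqrt\varepsilon\,U$. Then

$$\operatorname{div}(\sigma_A\nabla u)=0,\qquad H=\varepsilon g\ \text{ on }\Gamma\setminus\{0\},\qquad|\nabla u|^2\le C\varepsilon/r,\qquad\|\omega\|_{X^4}\le C\varepsilon .\tag{5.2}$$

Moreover $g\not\equiv0$. Otherwise $\nabla U$ would vanish on both sides of $\Gamma$, and $U$ would be constant by unique continuation.

It remains to prove that $(A,u)$ is an entire minimizer when $\varepsilon$ is small. Let $(A',u')$ be a competitor in some ball, let $\nu'$ be the normal of $A'$, and put $\chi=1_{A'}-1_A$. Energies are computed in a sufficiently large ball centred at $0$. All constants below are independent of $\varepsilon$, of the competitor and of the ball.

Put $t=(\vartheta-\vartheta_0)\circ\Psi^{-1}$. Then $A=\{t<0\}$, and $\chi$ has the sign of $t$ wherever $\chi\neq0$.

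### 5.2. The perimeter deficit

For $y\ne0$ let

$$Z_0=\frac V{|V|},\qquad V=\Big(12|y|\,x,\ \big(18|x|^2-5|y|^2\big)\frac y{|y|}\Big).$$

This is the normalized gradient of $(6|x|^2-|y|^2)|y|^3$. It is used on one side of the cone in [Liu], and we use it on both sides. It equals the outer normal on $\partial A_0$. With $s=6|x|^2/|y|^2$, direct computation gives

$$|V|^2=|y|^4(9s^2-6s+25),\qquad\operatorname{div}V=|y|(18s-16),\qquad\tfrac12V\cdot\nabla|V|^2=|y|^5(198s^2+108s-250).$$

Therefore

$$\operatorname{div}Z_0=\frac{6(s-1)(27s^2-48s+25)}{|y|\,(9s^2-6s+25)^{3/2}} .$$

Both quadratic polynomials have negative discriminant. So $k=(\operatorname{div}Z_0)\circ\Psi^{-1}$ is locally integrable, has the sign of $t$, and satisfies

$$|k|\ge c|t|/r.\tag{5.3}$$

Define a unit vector field $Z$ and a function $G$ by

$$Z\circ\Psi=\frac{(D\Psi)^{-T}Z_0}{|(D\Psi)^{-T}Z_0|},\qquad G=\operatorname{div}Z-k .$$

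The function $G$ is $(-1)$-homogeneous and vanishes outside the collar $\{|t|<t_0\}$. On $\Gamma$ the unit field $Z$ equals $\nu$, so $\operatorname{div}Z=H$ there. From (5.2) we get

$$G=\varepsilon g\ \text{ on }\Gamma,\qquad|G|+r|\nabla G|\le C\varepsilon/r .\tag{5.4}$$

The divergence theorem applies to $Z$ and to $t^2Z$. Indeed, these fields are bounded, have locally integrable divergence, and are locally Lipschitz off $\{y=0\}$. That subspace has codimension seven and is removed by a cutoff.

Applying the theorem to $Z$ gives

$$P(A')-P(A)=\mathcal D+\int\chi G,\qquad\text{where}\quad\mathcal D:=\int_{\partial^*A'}(1-Z\cdot\nu')\,d\mathcal H^8+\int|\chi||k|\ \ge0 .\tag{5.5}$$

Applying it to $t^2Z$ and using (5.3) gives

$$\int_{\partial^*A'}t^2\,Z\cdot\nu'\,d\mathcal H^8=\int\chi\operatorname{div}(t^2Z)\le C\mathcal D.$$

Since $|\nu'-Z|^2=2(1-Z\cdot\nu')$, it follows that

$$\int_{\partial^*A'}\big(|\nu'-Z|^2+t^2\big)\,d\mathcal H^8+\int|\chi|\frac{|t|}r\le C\mathcal D .\tag{5.6}$$

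### 5.3. Approximation by a graph

On the collar we use the coordinates $(\xi,t)\in N\times I$, where

$$\xi=(\log r,\varphi,y/|y|)\in N=\mathbb R\times S^1\times S^6,\qquad I=(-t_0,t_0).$$

The product metric on $N\times I$ is uniformly equivalent to $r^{-2}dz^2$. For $h:N\to I$, let $A^h$ be the set that equals $\{t<h(\xi)\}$ in the collar and equals $A$ outside it.

**Lemma 10.** *For each small $\delta>0$ there is a Lipschitz function $h$ on $N$, vanishing for large $r$, such that $|h|+|\nabla h|\le\delta$ and*

$$\int_N(h^2+|\nabla h|^2)\,r^8d\xi+\int_{A'\triangle A^h}\frac{dz}r\le C_\delta\mathcal D .\tag{5.7}$$

*Proof.* This is a weighted form of the classical Lipschitz approximation. Outside the collar we have $|t|\ge t_0$, so (5.6) controls that part of the volume term.

Let $S\subset N\times I$ be the part of $A'$ in the collar. Let $\Sigma$ be its reduced boundary in $N\times I$, and let $\mathbf n=(\mathbf n_\xi,\mathbf n_t)$ and $da$ be the normal and the area measure in the product metric. In the collar, $\big|Z-\nabla t/|\nabla t|\big|\le C|t|$. By the equivalence of the metrics, $|\mathbf n-e_t|\le C(|\nu'-Z|+|t|)$. So (5.6) gives

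$$\int_\Sigma|\mathbf n-e_t|^2r^8\,da+\int_{N\times I}|\chi||t|\,r^8\,d\xi\,dt\le C\mathcal D .\tag{5.8}$$

In particular $\Sigma_b=\Sigma\cap\{\mathbf n_t<\frac12\}$ satisfies $\int_{\Sigma_b}r^8da\le C\mathcal D$.

Let $h_0(\xi)=\int_I\chi(\xi,t)\,dt$. Then $h_0\in BV_{\rm loc}(N)$, and $|Dh_0|$ is bounded by the projection to $N$ of the measure $|\mathbf n_\xi|\,da$ on $\Sigma$.

Call $\xi$ *regular* if its fibre meets $\Sigma$ in exactly one point, this point is not in $\Sigma_b$, and the slice of $S$ is the interval below it. The point is then $(\xi,h_0(\xi))$. Let $N_b$ be the set of non-regular $\xi$.

By the slicing theorem for sets of finite perimeter, almost every fibre meets $\Sigma$ exactly at the finitely many jump points of the slice, and the sign of $\mathbf n_t$ alternates along the fibre. For almost every $\xi\in N_b$ there are therefore two possibilities.

* The fibre misses $\Sigma$. Then the slice is empty or full, and $\int_I|\chi||t|\,dt=t_0^2/2$.
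* The fibre contains $b\ge1$ points of $\Sigma_b$. Then it contains at most $b+1\le2b$ other points of $\Sigma$.

Let $\mu$ be the sum of $1_{N_b}d\xi$ and the projection to $N$ of the area measure of $\Sigma\cap(N_b\times I)$. The projection has Jacobian $|\mathbf n_t|$, which is at least $\frac12$ outside $\Sigma_b$. The two possibilities above, the area formula and (5.8) give

$$\int_Nr^8\,d\mu\le C\mathcal D.$$

Put $\phi(\xi)=|h_0(\xi)|+2|\mathbf n_\xi(\xi,h_0(\xi))|$ for regular $\xi$, and $\phi=0$ on $N_b$. Since $t_0<1$,

$$|h_0|\,d\xi+|Dh_0|\le\phi\,d\xi+\mu,\qquad\int_N\phi^2r^8\,d\xi\le C\mathcal D .\tag{5.9}$$

Let $\mathcal M$ be the maximal operator on $N$ over balls of radius at most $1$. For small $\eta\in(0,1)$, let $N'$ be the set of Lebesgue points of $h_0$ at which $\mathcal M\phi+\mathcal M\mu\le\eta$. The weight $r^8$ is comparable to a constant on each unit ball of $N$. The $L^2$ and weak $L^1$ maximal inequalities therefore give

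$$\int_{N\setminus N'}r^8\,d\xi\le C_\eta\mathcal D .\tag{5.10}$$

On $N'$ we have $|h_0|\le\eta$. The usual pointwise estimate for $BV$ functions in terms of $\mathcal M|Dh_0|$ shows that $h_0|_{N'}$ is $C\eta$-Lipschitz. Extend it to a $C\eta$-Lipschitz function $h$ on $N$ with $|h|\le\eta$, and choose $\eta$ with $(C+1)\eta\le\delta$. For large $r$ the quantities $h_0$, $\phi$ and $\mu$ vanish, so $h$ vanishes too.

Almost every point of $N'$ is regular, because $\mathcal M\mu\ge1$ a.e. on $N_b$. Hence the slices of $A'$ and $A^h$ agree over almost all of $N'$. Since $\mu$ is concentrated on $N_b$, (5.9) also gives $|h|+|\nabla h|\le\phi$ a.e. on $N'$. So (5.9) controls the contribution of $N'$ to (5.7), and (5.10) controls the rest. ∎

Define $\Phi(\xi,t)=(\xi,t+\zeta(t)h(\xi))$ in the collar, and let $\Phi$ be the identity elsewhere. In Euclidean coordinates, write $\Phi=\mathrm{id}+Y$. Then $Y$ has compact support and vanishes outside the collar. In the collar,

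$$|Y|\le Cr|h|,\qquad|DY|\le C(|h|+|\nabla h|).$$

Fix $\delta$, independently of $\varepsilon$, so that $|DY|\le\frac12$. Then $\Phi$ is bi-Lipschitz, $\Phi(A)=A^h$, and

$$\int\frac{|DY|^2}r\,dz\le C\mathcal D .\tag{5.11}$$

On $\Gamma$ we have $Y=h\,\partial_t+O(rh^2)$. A Taylor expansion in $t$, using (5.4), gives

$$\int(1_{A^h}-1_A)G=\int_\Gamma G\,Y\cdot\nu\,d\mathcal H^8+O\Big(\varepsilon\int_Nh^2r^8\,d\xi\Big).$$

Combining this with (5.4), (5.5) and (5.7), we obtain

$$P(A')-P(A)\ge\mathcal D+\varepsilon\int_\Gamma g\,Y\cdot\nu\,d\mathcal H^8-C\varepsilon\mathcal D .\tag{5.12}$$

### 5.4. The bulk energy

Let $j=\sigma_A\nabla u$, and let

$$\tilde j=\Big(\frac{D\Phi\, j}{\det D\Phi}\Big)\circ\Phi^{-1}$$

be its Piola transform. Since $\Phi$ preserves $r$, we have $|\tilde j|^2\le C\varepsilon/r$. The field $j$ is divergence free, and $u'\circ\Phi-u$ has compact support. Hence

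$$\int\tilde j\cdot\nabla u'=\int j\cdot\nabla(u'\circ\Phi)=\int\sigma_A|\nabla u|^2 .$$

The inequality $\sigma_{A'}|\nabla u'|^2\ge2\tilde j\cdot\nabla u'-\sigma_{A'}^{-1}|\tilde j|^2$ and the volume bound in (5.7) now give

$$\int\sigma_{A'}|\nabla u'|^2\ge2\int\sigma_A|\nabla u|^2-\int\sigma_{A^h}^{-1}|\tilde j|^2-C\varepsilon\mathcal D .\tag{5.13}$$

Let $T=\sigma_A\big(|\nabla u|^2I-2\nabla u\otimes\nabla u\big)$. Change variables, expand to first order in $DY$, and use (5.2) and (5.11). The result is

$$\int\sigma_{A^h}^{-1}|\tilde j|^2=\int\sigma_A\frac{|D\Phi\,\nabla u|^2}{\det D\Phi}=\int\sigma_A|\nabla u|^2-\int T:DY+O(\varepsilon\mathcal D).\tag{5.14}$$

Since $u$ is harmonic in each phase, $T$ is divergence free in each phase. On $\Gamma$, the tangential part of $T\nu$ is $-2(j\cdot\nu)\nabla_{\rm tan}u$, which has no jump. The normal part is $\sigma_A|\nabla_{\rm tan}u|^2-\sigma_A^{-1}(j\cdot\nu)^2$. By (5.1), its value from inside $A$ minus its value from outside is $-\varepsilon g$. Integration by parts gives

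$$\int T:DY=-\varepsilon\int_\Gamma g\,Y\cdot\nu\,d\mathcal H^8 .$$

The origin contributes nothing, because $|T||Y|$ is bounded. Substituting into (5.13) and (5.14), we get

$$\int\sigma_{A'}|\nabla u'|^2-\int\sigma_A|\nabla u|^2\ge-\varepsilon\int_\Gamma g\,Y\cdot\nu\,d\mathcal H^8-C\varepsilon\mathcal D .\tag{5.15}$$

When we add (5.12) and (5.15), the interface integrals cancel:

$$\mathcal J(A',u')-\mathcal J(A,u)\ge(1-C\varepsilon)\,\mathcal D .$$

The constant $C$ does not depend on $\varepsilon$ or on the competitor. So $(A,u)$ is an entire minimizer for small $\varepsilon>0$. Its mean curvature is $\varepsilon g\not\equiv0$. The function $u$ is nonzero and $\frac12$-homogeneous, so it is not of class $C^{0,s}$ at the origin for any $s>\frac12$. ∎
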